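# The boundary of the range of super-Brownian motion: zeros of the local time, Minkowski content and dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider super-Brownian motion with $(1+\beta)$-stable branching, $0<\beta\le1$, in any dimension $d\ge2$ in which it has a local time. We prove that the local time is positive exactly on the interior of the range. We also prove that the boundary of the range almost surely has a positive and finite Minkowski content, and we compute its dimension. For $\beta=1$ this answers an open question of Hong, Mytnik and Perkins and proves three conjectures of Hong. For $\beta<1$ the dimension formula is also new.

## 1. Introduction

Fix $0<\beta\le1$ and put $q=1+\beta$ and $a=2/\beta$. Let $X$ be the superprocess in $\mathbb R^d$ with spatial generator $\Delta$ and branching mechanism $\psi(u)=u^q$. Other normalizations differ by linear changes of space and time. Write $P_\mu$ for its law started from a finite measure $\mu$, and $\mathbb N_y$ for its canonical measures. The occupation measure and the range are
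$$\mathcal O=\int_0^\infty X_t\,dt,\qquad \mathcal R=\operatorname{supp}\mathcal O .$$
We assume throughout that
$$2\le d<2+2/\beta,\qquad\text{so that}\quad \nu:=a+2-d>0 .$$
Then $\mathcal O$ is absolutely continuous [F, MP1]. Define
$$L(x)=\sup\{c\ge0:\ \mathcal O\ge c\cdot\mathrm{Leb}\text{ on some neighbourhood of }x\}.$$
This function is lower semicontinuous, and Lemma 4 shows that it is a density of $\mathcal O$. We call it the local time. For $\beta=1$ it agrees off $\operatorname{supp}\mu$ with Sugitani's continuous version [S].

### Previous results

**Quadratic branching ($\beta=1$, $d=2,3$).** Mytnik and Perkins [MP2] proved that $\partial\{L>0\}$ has dimension $4-2\sqrt2$ if $d=2$ and $(9-\sqrt{17})/2$ if $d=3$. Hong, Mytnik and Perkins [HMP] proved the same, locally, for its subset $\partial\mathcal R$. They left open whether the two sets are equal, and even whether $L$ has isolated zeros.

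Hong [H] constructed a boundary local time measure with support $\partial\mathcal R$. He conjectured that it is the scaling limit of Lebesgue measure on $\{0<L<\varepsilon\}$, and on the $\varepsilon$-neighbourhood of $\partial\mathcal R$, and that it almost surely gives the Minkowski content of $\partial\mathcal R$ [H, Conjectures 1–3].

**Stable branching ($\beta<1$).** In dimension one, Chen and Hong [CH] determined where the local time is differentiable, and Hong, Yang and Zhang [HYZ] proved that $\{L>0\}$ is an interval and found the rate of vanishing at its ends. For $d\ge2$ the local time is unbounded on every open set charged by $\mathcal O$ [MP1]. We know of no earlier result on $\partial\mathcal R$ in this case.

### New results

Put $A=a\nu$, and let $p$ be the positive root of $p(p+2-d)=qA$:
$$p=\frac{d-2}2+\sqrt{\frac{(d-2)^2}4+\Big(2+\frac2\beta\Big)\Big(2+\frac2\beta-d\Big)},\qquad \alpha=p-a,\qquad d_f=d-\alpha .$$
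Since $A<qA=(a+1)(a+3-d)-(d-1)$, we have $0<\alpha<1$. For $d=2$, $d_f=2-2/(1+\sqrt{1+\beta})$.

**Theorem 1.** *Let $\Omega=\mathbb R^d\setminus\operatorname{supp}\mu$. The following hold $P_\mu$-almost surely.*

1. *$\{L>0\}\cap\Omega=\operatorname{int}\mathcal R\cap\Omega$.*
2. *As $\varepsilon\downarrow0$, the measures $\varepsilon^{-\alpha}\mathbf 1\{\operatorname{dist}(x,\partial\mathcal R)<\varepsilon\}\,dx$ converge vaguely on $\Omega$ to a Radon measure $\mathcal M$ whose support is $\partial\mathcal R\cap\Omega$.*
3. *$\dim_H(\partial\mathcal R\cap U)=d_f$ for every open $U\subset\Omega$ that meets $\partial\mathcal R$.*

*Under $P_{\delta_0}$ and under $\mathbb N_0$ these statements hold with $\Omega=\mathbb R^d$. In particular, $\partial\{L>0\}=\partial\mathcal R$, the local time has no isolated zeros, and the $d_f$-dimensional Minkowski content of $\partial\mathcal R$ exists and lies in $(0,\infty)$.*

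The convergence in part 2 is a case of a law of large numbers for local statistics of the boundary. Let $B_r=B(0,r)$ be the open ball, and put $\mathcal O^{x,\varepsilon}(\cdot)=\varepsilon^{-a-2}\mathcal O(x+\varepsilon\,\cdot)$.

**Theorem 2.** *Let $G$ be a measurable function of $\mathcal O|_{B_1}$ such that, for some $c,C>0$,*
$$G(0)=0,\qquad |G|\le C\exp\big(-c\inf\nolimits_{B_1}L\big).\tag{1}$$
*There is a constant $c(G)$, independent of $\mu$, such that for every $\phi\in C_c(\Omega)$,*
$$\varepsilon^{-\alpha}\int\phi(x)\,G(\mathcal O^{x,\varepsilon})\,dx\longrightarrow c(G)\,\mathcal M(\phi).$$
*The convergence holds in $L^1(P_\mu)$ as $\varepsilon\downarrow0$, and almost surely along $\varepsilon=\tau^n$ for each $\tau\in(0,1)$. If $G\ge0$ and $\mathbb N_y(G)>0$ for all $|y|=2$, then $c(G)>0$.*

**Corollary 3.** *There are $c_1,c_2>0$ such that, vaguely on $\Omega$ as $\lambda\to\infty$,*
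$$\lambda^{\alpha/\nu}\mathbf 1\{0<L(x)<1/\lambda\}\,dx\to c_1\mathcal M,\qquad \lambda^{1+\alpha/\nu}L(x)e^{-\lambda L(x)}\,dx\to c_2\mathcal M .$$
*The first limit is almost sure. The second holds in probability, and almost surely along geometric sequences. Under $P_{\delta_0}$ and $\mathbb N_0$ the almost sure limits hold weakly on $\mathbb R^d$.*

For $\beta=1$ the second limit is Hong's definition of the boundary local time measure. Thus Theorem 1 and Corollary 3 prove his three conjectures.

### Method

As in [MP2], the exponent $p$ comes from linearizing $\Delta u=u^q$ at its singular solution. Earlier work then relies on sharp two-point estimates. We instead subtract from each local statistic its conditional mean given an exit measure. The differences at two points are uncorrelated unless a cluster travels between them, and a one-point estimate suffices to control this (Section 5).

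For part 1 of Theorem 1, we show that if a ball is covered by $\mathcal R$, then suitably rescaled masses tend to infinity uniformly inside it. This excludes zeros (Section 7). The proofs do not use the results of [MP2, HMP, H].

## 2. Standard facts

We write $|m|$ for the mass of a measure $m$, and also $|S|$ for the volume of a set $S$. Constants $c,C\in(0,\infty)$ may change from line to line. Put
$$V(y)=c_0|y|^{-a},\qquad c_0=A^{1/\beta}.$$
This is the maximal solution of $\Delta u=u^q$ in $\mathbb R^d\setminus\{0\}$. The following facts are standard; see [D1, D2, LG] and [DL, Chapter 4]. For the special Markov property of Lévy snakes see also [RR].

**(F1) Clusters.** Under $P_\mu$, $X$ is the sum of the atoms, called clusters, of a Poisson process with intensity $\mathbb N_\mu=\int\mathbb N_y\,\mu(dy)$. Under $\mathbb N_y$ the range is compact and contains $y$, and $\sigma=|\mathcal O|\in(0,\infty)$. Moreover
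$$\mathbb N_y(1-e^{-\lambda\sigma})=\lambda^{1/q},\qquad \mathbb N_y(\mathcal R\not\subset B(y,r))=Cr^{-a},\qquad \mathbb N_y(x\in\mathcal R)=V(y-x).$$
So, $P_\mu$-a.s., $\operatorname{supp}\mu\subset\mathcal R$, and each compact subset of $\Omega$ is met by finitely many clusters.

**(F2) Scaling.** The model is invariant under isometries. The map $\mathcal O\mapsto\mathcal O^{x,\varepsilon}$ sends $\mathbb N_{x+\varepsilon y}$ to $\varepsilon^{-a}\mathbb N_y$. It multiplies local times by $\varepsilon^{-\nu}$, and initial and exit masses by $\varepsilon^{-a}$.

**(F3) Special Markov property.** Let $K$ be a closed ball, a union of two disjoint closed balls, or the complement of an open ball. The exit measure $Z_K$ is the mass frozen on first reaching $K$. Initial mass in $K$ is frozen at once.

Suppose the process starts away from $K$, under $P_\mu$ or $\mathbb N_y$. Then $Z_K$ is carried by $\partial K\cap\mathcal R$. It is measurable for the $\sigma$-field $\mathcal F_K$ of the frozen process, which increases as $K$ decreases. The occupation measure $\mathcal O^K$ before freezing is $\mathcal F_K$-measurable and vanishes on $\operatorname{int}K$. Given $\mathcal F_K$, the continuation is a Poisson process of clusters with intensity $\mathbb N_{Z_K}$. Its occupation measure is $\mathcal O-\mathcal O^K$, and its exit measure on $K'\subset K$ is $Z_{K'}$.

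We use versions of $Z_{\bar B(x,r)}$ that are jointly measurable in $x$ and the sample point.

**(F4) Equations.** Let $\mathsf H$ and $\mathsf G$ be the harmonic extension and Green operators of $K^c$. For bounded $f\ge0$ on $\partial K$ we have $\mathbb N_y(Z_K(f))=\mathsf Hf(y)$, and $u(y)=\mathbb N_y(1-e^{-Z_K(f)})$ satisfies $u+\mathsf G\psi(u)=\mathsf Hf$. In particular $\Delta u=\psi(u)$ off $K$, with boundary values $f$ if $f$ is continuous.

The functions $\mathbb N_y(Z_K\ne0)$ and, for any closed $K$, $\mathbb N_y(\mathcal R\cap K\neq\emptyset)$ also solve $\Delta u=\psi(u)$ off $K$. For smooth bounded $f\ge0$ on $\mathbb R^d$, $u(y)=\mathbb N_y(1-e^{-\mathcal O(f)})$ is a bounded solution of $\Delta u=\psi(u)-f$.

**(F5) Tilting.** For $\theta\ge0$, the measures $\mathbb N^\theta_y=e^{-\theta^q\sigma}\,\mathbb N_y$ are the canonical measures of the superprocess with mechanism $\psi_\theta(v)=(\theta+v)^q-\theta^q$. We denote its laws by $P^\theta_\mu$. Facts (F3) and (F4) hold for it, with $\psi_\theta$ in place of $\psi$.

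We also use the comparison principle for these equations, and the Mecke formula for Poisson processes.

Under $P_{\delta_y}$, with positive probability exactly one cluster leaves $B(y,r)$, and its law is then $\mathbb N_y(\,\cdot\mid\mathcal R\not\subset B(y,r))$. Hence almost sure local statements on $\mathbb R^d\setminus\{y\}$ **transfer** from $P_{\delta_y}$ to $\mathbb N_y$.

## 3. The lower semicontinuous local time

**Lemma 4.** *$\mathcal O(dx)=L(x)\,dx$, $P_\mu$-a.s. and $\mathbb N_y$-a.e.*

*Proof.* Let $0\le\varphi\in C_c^2(\mathbb R^d)$. By the martingale problem for $X$ [ER], the process $\exp\big(-X_t(\varphi)+\int_0^tX_s(\Delta\varphi-\varphi^q)\,ds\big)$ is a positive local martingale. Since $X$ dies out, Fatou's lemma gives
$$E_\mu\exp\mathcal O(\Delta\varphi-\varphi^q)\le1.\tag{2}$$

Let $\rho$ be a smooth, radially nonincreasing probability density with $\{\rho>0\}=B_1$. Put $\rho_r=r^{-d}\rho(\cdot/r)$ and $L_r=\mathcal O*\rho_r$. Let $\Phi$ be the radial function that vanishes off $B_1$ and satisfies $\Delta\Phi=\rho-\rho_{1/2}$. Its radial derivative is given by
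$$-\Phi'(s)=Cs^{1-d}\int_{s<|y|<2s}\rho(y)\,dy .$$
Thus $0\le\Phi\le C\rho$.

Take $\varphi=r^{-\nu/2}r^{2-d}\Phi((\cdot-x)/r)$. Since $d+q(2-d)=\beta\nu$,
$$\mathcal O(\Delta\varphi-\varphi^q)\ge r^{-\nu/2}\big[L_r(x)-L_{r/2}(x)-Cr^{\beta\nu/2}L_r(x)\big].$$
By (2), outside an event of probability at most $\exp(-r^{-\nu/4})$,
$$L_{r/2}(x)\ge(1-Cr^{\beta\nu/2})L_r(x)-r^{\nu/4}.$$

Apply this with $r=2^{-n}$ at all points of a grid of mesh $r^{d+2}$ in $B_{2/r}$. The functions $L_r$ and $L_{r/2}$ are Lipschitz with constant $C\sigma r^{-d-1}$. By Borel–Cantelli, there is a.s. a summable sequence $\delta_n\ge0$ such that, for all large $n$,
$$1+L_{2^{-n-1}}\ge(1-\delta_n)(1+L_{2^{-n}})\quad\text{on }B_{2^n}.$$
So on each compact set the continuous functions $(1+L_{2^{-n}})\prod_{k\ge n}(1-\delta_k)$ are eventually nondecreasing in $n$. Hence $\ell=\lim_n L_{2^{-n}}$ exists everywhere in $[0,\infty]$ and is lower semicontinuous.

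By Lebesgue's differentiation theorem, $\ell$ is a density of $\mathcal O$. Lower semicontinuity then gives $L\ge\ell$, and the definition of $L$ gives $\ell\ge L$. The statement under $\mathbb N_y$ follows by transfer. ∎

**Lemma 5.** *For each ball $B$ there is $c>0$ such that $\zeta(y)=\mathbb N^1_y(\inf_BL\ge c)$ is bounded away from zero on compact sets. The same therefore holds for $\mathbb N_y$.*

*Proof.* By Lemma 4, the open set $\{L>0\}$ is nonempty $\mathbb N_0$-a.e. So $\mathbb N_0(\inf_{B'}L\ge c)>0$ for some ball $B'$ and some $c>0$. By scaling we may take the radius of $B'$ larger than that of $B$. Since $\mathbb N^1_y$ and $\mathbb N_y$ are equivalent, translation shows that $\zeta>0$ on a nonempty open set.

The event in question occurs if it occurs for one of the clusters issued from $X_1$. As $\psi_1(v)\le3v$ on $[0,1]$, the log-Laplace equation gives
$$\zeta(y)\ge\mathbb N_y^1\big(1-e^{-X_1(\zeta\wedge1)}\big)\ge e^{-3}\,e^{\Delta}(\zeta\wedge1)(y).$$
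The right side is continuous and positive. ∎

## 4. The exterior problem

Let $\mathbb S$ be the unit sphere. For $|y|>1$ and continuous $f>0$ on $\mathbb S$, put
$$u_f(y)=\mathbb N_y\big(1-e^{-Z_{\bar B_1}(f)}\big),\qquad u_\infty(y)=\mathbb N_y(Z_{\bar B_1}\ne0).$$
These are positive solutions of $\Delta u=u^q$ that vanish at infinity. First-order asymptotics for such solutions go back to Véron [V]. We need the next order too.

**Lemma 6.** *There is $\gamma>0$ such that each of these functions equals $V(y)(1+O(|y|^{-\gamma}))$ as $|y|\to\infty$. If $u\le\tilde u$ are two different ones, then $|y|^p(\tilde u-u)(y)$ has a limit in $(0,\infty)$.*

*Proof.* Let $W_s(y)=V(y)(1-s|y|^{-\gamma})^{-a}$, and write $W_s=V(1+z)^a$. Then $z>-1$ has the sign of $s$. Direct differentiation gives
$$\Delta W_s-W_s^q=-\frac{zW_s}{|y|^2}\Big[2A-a\gamma(\gamma+2a+2-d)+\big(A-a(a+1)\gamma^2\big)z\Big].$$
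For small $\gamma$ the bracket is positive for all $z>-1$. So on $\{|y|^\gamma>2\}$, $W_2$ is a supersolution with infinite boundary values. Likewise $W_{-s}$ is a subsolution for $s>0$, and its boundary values tend to $0$ as $s\to\infty$. Comparison gives $W_{-s}\le u\le W_2$ for large $s$. This proves the first claim.

Write $r=|y|$. The difference $w=\tilde u-u$ solves $\Delta w=Pw$ with $P=qAr^{-2}(1+O(r^{-\gamma}))$. It is positive by the strong maximum principle. The functions $h_\pm=r^{-p}(1\pm r^{-\gamma/2})$ satisfy
$$\Delta h_\pm-Ph_\pm=\pm c\,r^{-p-2-\gamma/2}+O(r^{-p-2-\gamma})$$
with $c>0$. By the maximum principle, for large $r$ we have $w\ge c'h_+$, and $\max_{|y|=r}w/h_-$ is nonincreasing in $r$. So this maximum has a limit $\kappa\in(0,\infty)$.

As $R\to\infty$, the functions $R^pw(R\,\cdot)$ and their Laplacians are locally bounded on $\mathbb R^d\setminus\{0\}$. They are therefore precompact for locally uniform convergence. Any limit $h$ solves $\Delta h=qAr^{-2}h$ and has $\max_{|y|=r}h=\kappa r^{-p}$ for every $r$. The strong maximum principle, applied to $\kappa r^{-p}-h\ge0$, gives $h=\kappa r^{-p}$. ∎

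## 5. The law of large numbers

Let $\mathcal Z$ be the space of finite measures on $\mathbb S$ with the weak topology. It is locally compact. Put
$$Z^{x,\varepsilon}(\cdot)=\varepsilon^{-a}Z_{\bar B(x,\varepsilon)}(x+\varepsilon\,\cdot)\in\mathcal Z .$$
An *observable* $H$ is one of the following:

- a function $G$ satisfying (1), in which case $H^{x,\varepsilon}=G(\mathcal O^{x,\varepsilon})$;
- a measurable $F:\mathcal Z\to\mathbb R$ with $F(0)=0$ and $|F(Z)|\le Ce^{-c|Z|}$, in which case $H^{x,\varepsilon}=F(Z^{x,\varepsilon})$.

In both cases $\bar H$ denotes the exponential majorant. It decreases when clusters are added. We shall use the observables
$$F_f(Z)=e^{-Z(f)}\mathbf 1\{Z\ne0\}\quad(f>0\text{ continuous}),\qquad N=F_{c_0/2},\qquad M(Z)=|Z|e^{-c_0|Z|}.$$
Densities similar to $M$ appear in [H].

For $R\ge2$ and $Z\in\mathcal Z$, define
$$T_RH(Z)=R^\alpha E_Z\big[H^{0,1/R}\big].$$
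The functional $\inf_{B_1}L$ is superadditive over clusters, and exit measures are additive. So the exponential formula for Poisson processes, with Lemma 5 or the positivity of $u_c$, gives
$$E_Z\big[\bar H^{0,1/R}\big]\le Ce^{-c|Z|},\tag{3}$$
uniformly for $R$ in bounded subsets of $[2,\infty)$. Hence $T_RH$ is an observable. By (F2) and (F3),
$$E_\mu\big[R^\alpha H^{x,\varepsilon/R}\,\big|\,\mathcal F_{\bar B(x,\varepsilon)}\big]=(T_RH)^{x,\varepsilon},\qquad T_RT_{R'}=T_{RR'}.\tag{4}$$

In estimates under $P_\mu$, the points $x,x_1,x_2$ lie in a fixed compact subset of $\Omega$, and $\varepsilon$ is small. Lemma 6 gives the one-point estimate
$$E_\mu F_c^{x,\varepsilon}\le\int\varepsilon^{-a}(u_\infty-u_c)\Big(\frac{y-x}\varepsilon\Big)\mu(dy)\le C\varepsilon^\alpha\qquad\text{for each }c>0.\tag{5}$$

### Decorrelation

**Lemma 7.** *Let $H$ be an observable and $\xi_x=R^\alpha H^{x,\varepsilon/R}-(T_RH)^{x,\varepsilon}$. Uniformly for $R$ in bounded subsets of $[2,\infty)$,*
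$$|E_\mu\,\xi_{x_1}\xi_{x_2}|\le C\varepsilon^\alpha\min\big\{1,(\varepsilon/|x_1-x_2|)^a\big\}.$$

*Proof.* Let $K_i=\bar B(x_i,\varepsilon)$. The variable $\xi_{x_i}$ is a bounded function $\xi_i(I_i)$ of the data
$$I_i=\big(Z_{K_i},\ Z_{\bar B(x_i,\varepsilon/R)},\ \mathcal O|_{B(x_i,\varepsilon/R)}\big),$$
which add when processes are superposed. It vanishes when $Z_{K_i}=0$. Summing the majorants of its two terms gives a decreasing function $\bar\xi_i$ with $|\xi_i|\le\bar\xi_i$. For an initial measure $Z$ on $\partial K_i$, the definition of $T_R$ and (3) give
$$E_Z\,\xi_i=0,\qquad E_Z\,\bar\xi_i\le C\exp(-c\varepsilon^{-a}|Z|).\tag{6}$$
By (F3) and (5), $E_\mu\xi_{x_i}^2\le C\varepsilon^\alpha$. This settles the case $|x_1-x_2|\le C_1\varepsilon$, for any fixed $C_1$.

Now let $|x_1-x_2|>C_1\varepsilon$ with $C_1$ large, and put $\eta=(\varepsilon/|x_1-x_2|)^a$. Write $P'$ and $E'$ for conditioning on $\mathcal F_{K_1\cup K_2}$. Let $Z_i$ be the part of $Z_{K_1\cup K_2}$ on $\partial K_i$, and $Y_i=\varepsilon^{-a}|Z_i|$. Under $P'$ the continuation is a sum of independent processes $X^1,X^2$ started from $Z_1,Z_2$, and $I_i=I_i(X^1)+I_i(X^2)$.

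Let $n_i$ be the number of clusters of $X^i$ that meet the other ball. It is Poisson with mean at most $C\eta Y_i$, by (F1).

By (6), the variables $\xi_i'=\xi_i(I_i(X^i))$ are independent and centred under $P'$. They equal $\xi_{x_i}$ when $n_1=n_2=0$. Both $|\xi_i'|$ and $|\xi_{x_i}|$ are at most $\bar\xi'_i=\bar\xi_i(I_i(X^i))$. Therefore
$$|E'\xi_{x_1}\xi_{x_2}|\le2E'\big[(n_1+n_2)\,\bar\xi_1'\bar\xi_2'\big].$$
Adding a cluster decreases $\bar\xi_i'$, so the Mecke formula gives $E'[n_i\bar\xi_i']\le E'[n_i]\,E'[\bar\xi'_i]$. With (6), we get
$$|E'\xi_{x_1}\xi_{x_2}|\le C\eta\,(Y_1+Y_2)\,e^{-c(Y_1+Y_2)}.$$

On $\{n_2=0\}$ we have $|Z^{x_1,\varepsilon}|=Y_1$. If $C_1$ is large, then $P'(n_2=0)\ge e^{-C\eta Y_2}\ge e^{-cY_2}$. Hence, by (5),
$$E_\mu\big[Y_1e^{-c(Y_1+Y_2)}\big]\le E_\mu\big[|Z^{x_1,\varepsilon}|e^{-c|Z^{x_1,\varepsilon}|}\big]\le C\varepsilon^\alpha .$$
The term with $Y_2$ is symmetric. ∎

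### Convergence to a fixed point

For $F$ on $\mathcal Z$, put $\|F\|=\sup_{Z\ne0}|F(Z)|/N(Z)$.

**Lemma 8.** *We have $T_RM=M$. If $H=F_f$, or if $H=G$ satisfies (1), there is a number $\kappa(H)$ with*
$$\|T_RH-\kappa(H)M\|\to0\qquad(R\to\infty).$$
*If $G\ge0$ and $\mathbb N_y(G)>0$ for all $|y|=2$, then $\kappa(G)>0$.*

*Proof.* **Step 1: exponentials.** By Lemma 6 and the mean value theorem,
$$T_RF_f(Z)=R^\alpha\Big[e^{-Z(R^au_f(R\,\cdot))}-e^{-Z(R^au_\infty(R\,\cdot))}\Big]=(\kappa+o(1))\,|Z|\,e^{-(c_0+o(1))|Z|}.$$
Here $\kappa=\lim|y|^p(u_\infty-u_f)>0$, and the terms $o(1)$ are uniform in $Z$. This proves the claim for $F_f$. Letting $R'\to\infty$ in $T_RT_{R'}F_f=T_{RR'}F_f$ gives $T_RM=M$.

**Step 2: $T_2G$ is continuous.** For $|z|>1/2$, let $\mathbb Q_z$ be the image of $\mathbb N_z$ under $\mathcal O|_{B_{1/2}}$, restricted to nonzero measures. We show that $z\mapsto\mathbb Q_z$ is continuous on $\mathbb S$ in total variation. Put $u(z)=|\mathbb Q_z|$ and $g(z)=\mathbb Q_z(E)$, where $E$ is a measurable set of nonzero measures.

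Fix $z_0\in\mathbb S$ and $s<1/4$. Let $Z'$ be the exit measure on $B(z_0,s)^c$, and $m=Z'(u)$. By (F3), for $z\in B(z_0,s)$,
$$g(z)=\mathbb N_z\big(P_{Z'}(\mathcal O|_{B_{1/2}}\in E)\big),\qquad u(z)=\mathbb N_z(1-e^{-m}).$$
Under $P_{Z'}$ the number $n$ of clusters charging $B_{1/2}$ is Poisson with mean $m$. The mean number of clusters whose restriction lies in $E$ is $Z'(g)$. Thus
$$\big|P_{Z'}(\mathcal O|_{B_{1/2}}\in E)-Z'(g)\big|\le E_{Z'}[n;\,n\ge2]\le2(m-1+e^{-m}).$$
Integrating and using (F4), we get $|g-\mathsf Hg|\le2(\mathsf Hu-u)=2\mathsf G(u^q)\le Cs^2$ on $B(z_0,s)$. The function $\mathsf Hg$ is harmonic and bounded by $C$. So, for $|z-z_0|<s/2$ and uniformly in $E$,
$$|g(z)-g(z_0)|\le C\big(s^2+|z-z_0|/s\big).$$

This proves continuity of $z\mapsto\mathbb Q_z$. As $\mathbb S$ is compact, the intensity $\int\mathbb Q_z\,Z(dz)$ is then continuous in $Z\in\mathcal Z$ for total variation. So is the law of the corresponding Poisson process. Hence $T_2G$ is continuous.

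**Step 3: approximation.** By (3) and Step 2, $e^{c|Z|}T_2G(Z)$ belongs to $C_0(\mathcal Z)$ for small $c>0$. By Stone–Weierstrass, the functions $e^{-Z(f)}$ with $f>0$ continuous span a dense subspace of $C_0(\mathcal Z)$. So for each $\eta>0$ there is a finite linear combination $\tilde F$ of the $F_f$ with $|T_2G-\tilde F|\le\eta F_c$. Since $T_R$ is a positive operator, Step 1 gives a number $\kappa_\eta$ with
$$\limsup_{R\to\infty}\|T_{2R}G-\kappa_\eta M\|\le C\eta .$$
Thus $\kappa_\eta$ converges as $\eta\to0$, and its limit is the required $\kappa(G)$.

**Step 4: positivity.** By Step 2 and scaling, $\mathbb N_y(G)$ is continuous, hence bounded away from zero, on $\{|y|=2\}$. Restricting to the event that exactly one cluster charges $B_{1/2}$ gives
$$T_2G(Z)\ge c|Z|e^{-C|Z|}\ge c\,(F_C-F_{C+1})(Z).$$
Finally $\kappa(F_C)-\kappa(F_{C+1})=\lim|y|^p(u_{C+1}-u_C)>0$ by Lemma 6. ∎

### Proof of Theorem 2 and of the convergence in Theorem 1

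Fix $0\le\phi\in C_c(\Omega)$, and let $S_\varepsilon H$ be the measure $\varepsilon^{-\alpha}H^{x,\varepsilon}dx$. Since $1+\alpha<2\le\min(a,d)$, Lemma 7 gives
$$E_\mu\big[S_{\varepsilon/R}H(\phi)-S_\varepsilon T_RH(\phi)\big]^2\le C\varepsilon^{-\alpha}\iint\phi(x_1)\phi(x_2)\Big(\frac\varepsilon{|x_1-x_2|}\Big)^{1+\alpha}dx_1dx_2\le C\varepsilon.\tag{7}$$

Put $\Lambda_\varepsilon=S_\varepsilon M$. Every number at least $2$ is a product of numbers in $[2,4]$. So (7) and $T_RM=M$ give $\|\Lambda_\varepsilon(\phi)-\Lambda_{\varepsilon'}(\phi)\|_{L^2}\le C\sqrt\varepsilon$ for $\varepsilon'\le\varepsilon/2$. Hence $\Lambda_\varepsilon(\phi)$ converges in $L^2$ at rate $\sqrt\varepsilon$, and a.s. along geometric sequences. Using a countable dense family of test functions, we write the limit as $\Lambda(\phi)$ for a random Radon measure $\Lambda$ on $\Omega$. By (4), $E_\mu\Lambda_\varepsilon(\phi)$ does not depend on small $\varepsilon$. Therefore
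$$E_\mu\Lambda(\phi)>0\qquad\text{if }\mu\ne0\text{ and }\phi\ne0.\tag{8}$$

Let $H$ be $G$ or $N$, and let $\eta>0$. By Lemma 8 and (7), for each sufficiently large $R$,
$$\big|S_{\varepsilon/R}H(\phi)-\kappa(H)\Lambda_\varepsilon(\phi)\big|\le\eta\,S_\varepsilon N(\phi)+e_\varepsilon,\qquad E_\mu e_\varepsilon^2\le C_R\,\varepsilon.\tag{9}$$
By (5), $E_\mu S_\varepsilon N(\phi)\le C$. Hence $S_\varepsilon G(\phi)\to\kappa(G)\Lambda(\phi)$ in $L^1$.

Now take $\varepsilon=\tau^n$ and $R=\tau^{-j}$, so that $e_{\tau^n}\to0$ a.s. Put $s_n=S_{\tau^n}N(\phi)$. With $H=N$ and $\eta=1/2$, (9) gives $s_{n+j}\le s_n/2+O(1)$. So $(s_n)$ is a.s. bounded. With $H=G$ and $\eta$ arbitrarily small, (9) then gives $S_{\tau^n}G(\phi)\to\kappa(G)\Lambda(\phi)$ a.s.

The function $G_\partial=\mathbf 1\{B_1\cap\partial\mathcal R\ne\emptyset\}$ satisfies (1), because it vanishes when $\inf_{B_1}L>0$. For $|y|=2$ and $Z=Z_{\bar B_{1/2}}$,
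$$\mathbb N_y(G_\partial)\ge\mathbb N_y(Z\ne0,\ 0\notin\mathcal R)=\mathbb N_y\big(e^{-Z(V)};\,Z\ne0\big)>0 .$$
So $\kappa(G_\partial)>0$. Set $\mathcal M=\kappa(G_\partial)\Lambda$ and $c(G)=\kappa(G)/\kappa(G_\partial)$. This gives Theorem 2.

Finally, $G_\partial^{x,\varepsilon}=\mathbf 1\{\operatorname{dist}(x,\partial\mathcal R)<\varepsilon\}$ is monotone in $\varepsilon$. For $\tau^{n+1}\le\varepsilon\le\tau^n$,
$$\tau^\alpha S_{\tau^{n+1}}G_\partial\le S_\varepsilon G_\partial\le\tau^{-\alpha}S_{\tau^n}G_\partial .$$
Letting $\tau\uparrow1$ through rationals gives $S_\varepsilon G_\partial\to\mathcal M$ vaguely, almost surely. ∎

*Proof of Corollary 3 on $\Omega$.* By Lemma 4, Fubini's theorem and (F2), $\mathbb N_y(0<L(0)<\infty)>0$ for $y\neq0$. Apply Theorem 2 to $G=L(0)e^{-L(0)}$, and to $G=\mathbf 1\{0<L(0)<t\}$ with $t$ large. For the indicator, the monotonicity argument just given applies. ∎

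## 6. Dimension and support

Let $d-2<s<d_f$. The Riesz energy $\|m\|_s^2=\iint|x-x'|^{-s}m(dx)m(dx')$ is positive definite on signed measures with bounded, compactly supported densities. Since $s+a>d$, Lemma 7 with $H=M$ gives
$$E_\mu\|\phi\,(\Lambda_{\varepsilon/2}-\Lambda_\varepsilon)\|_s^2\le C\varepsilon^{-\alpha}\int|z|^{-s}\min\{1,(\varepsilon/|z|)^a\}\,dz=C\varepsilon^{d_f-s}.$$
By the triangle inequality, $\sup_nE_\mu\|\phi\Lambda_{2^{-n}}\|_s^2<\infty$, where $n$ ranges over large integers. Lower semicontinuity of the energy and Fatou's lemma give $E_\mu\|\phi\mathcal M\|^2_s<\infty$. So a.s. $\mathcal M$ has no atoms, and every Borel set that it charges has dimension at least $d_f$.

Conversely, the convergence of $S_\varepsilon G_\partial$ shows that each compact subset of $\partial\mathcal R\cap\Omega$ is covered by $O(\varepsilon^{-d_f})$ balls of radius $\varepsilon$. It also shows that $\operatorname{supp}\mathcal M\subset\partial\mathcal R$. Parts 2 and 3 of Theorem 1 therefore follow from the next lemma. The idea of exploring with shrinking balls is from [HMP].

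**Lemma 9.** *$P_\mu$-a.s., $\partial\mathcal R\cap\Omega\subset\operatorname{supp}\mathcal M$.*

*Proof.* For a closed set $S$, let $\Sigma(S)$ be the set of points $z$ such that, for every $r>0$,
$$\limsup_{\varepsilon\to0}\varepsilon^{-\alpha}\big|\{x\in B(z,r):\operatorname{dist}(x,\partial S)<\varepsilon\}\big|>0.$$
Whether $z\in\Sigma(S)$ depends only on $S$ near $z$. Also $\Sigma(S\cup S')\subset\Sigma(S)\cup\Sigma(S')$, and a.s. $\Sigma(\mathcal R)\cap\Omega=\operatorname{supp}\mathcal M$. By (8) with $\mu=\delta_y$, (F1) and (F2), there are an integer $k\ge3$ and $c>0$ such that
$$\mathbb N_y\big(\Sigma(\mathcal R)\cap B(z,\delta)\ne\emptyset,\ \mathcal R\subset B(y,k\delta)\big)=c\,\delta^{-a}\qquad\text{whenever }|y-z|=3\delta.\tag{10}$$

Fix $x_0$ and $0<r_0<r_1$ such that $U=B(x_0,2r_1)$ has closure in $\Omega$. Put $\varrho=\operatorname{dist}(x_0,\mathcal R)$ and
$$E=\{r_0<\varrho\le r_1,\ \Sigma(\mathcal R)\cap U=\emptyset\}.$$
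Every point of $\partial\mathcal R$ is a limit of rational points outside $\mathcal R$. So it suffices to prove that $P_\mu(E)=0$.

For small $\delta$ and integers $j$ with $r_0\le j\delta\le r_1+2\delta$, put
$$K_j=\bar B(x_0,j\delta),\qquad Y_j=\delta^{-a}|Z_{K_j}|,\qquad E_j=\{(j-2)\delta<\varrho\le(j-1)\delta\}.$$
The events $E_j$ cover $E$. By (F1) and (F3),
$$P_\mu(E_j\mid\mathcal F_{K_j})\le CY_j,\qquad P_\mu\big((j-1)\delta<\varrho\le j\delta\mid\mathcal F_{K_j}\big)\ge e^{-CY_j}\mathbf 1\{Y_j>0\}.$$
The events in the second inequality are disjoint. Hence, for $0<\eta<1$,
$$\sum_jP_\mu(E_j,\,Y_j\le\eta)\le C\eta\sum_jP_\mu(0<Y_j\le1)\le C\eta .\tag{11}$$

Call a cluster $\omega$ issued from $y\in\partial K_j$ *good* if $\mathcal R(\omega)\subset B(y,k\delta)$ and $\Sigma(\mathcal R(\omega))$ meets $B(x_0,(j-2)\delta)$. By (10), the good clusters have conditional intensity at least $cY_j$ given $\mathcal F_{K_j}$. Let $n_j$ be the number of good clusters whose removal leaves a configuration in $E\cap E_j$. The Mecke formula gives
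$$c\eta\,P_\mu(E\cap E_j,\,Y_j>\eta)\le E_\mu n_j .$$

A cluster counted by $n_j$ is the only one that meets $B(x_0,(j-2)\delta)$, so $n_j\le1$. If $n_j=1$, then $(j-k)\delta\le\varrho\le j\delta$, and by locality of $\Sigma$ the event
$$D_\delta=\{\Sigma(\mathcal R)\cap U\text{ is nonempty and has diameter at most }2k\delta\}$$
occurs. Thus $\sum_jn_j\le(k+1)\mathbf 1_{D_\delta}$. With (11),
$$P_\mu(E)\le C\eta+C\eta^{-1}P_\mu(D_\delta).$$
Since $\mathcal M$ has no atoms, $P_\mu(D_\delta)\to0$ as $\delta\to0$. Now let $\eta\to0$. ∎

## 7. No zeros inside the range

The inclusion $\{L>0\}\subset\operatorname{int}\mathcal R$ is immediate. For the converse, fix an open ball $U$ with closure in $\Omega$. Fix a closed cube $Q_0$, of side $\varepsilon_0$ and centre $x_0$, with $\bar B(x_0,d\varepsilon_0)\subset U$. By countability it suffices to prove that
$$\text{a.s. on }\{U\subset\mathcal R\},\quad L\text{ has no zero in }Q_0.\tag{12}$$

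Let $b\ge8$ be an integer, to be chosen. Let $\mathcal Q_k$ be the subdivision of $Q_0$ into $b^{dk}$ closed cubes of side $\varepsilon_k=\varepsilon_0b^{-k}$. Write $x_Q$ for the centre of $Q$. The children of $Q\in\mathcal Q_k$ are its subcubes in $\mathcal Q_{k+1}$.

**Lemma 10.** *Suppose that each cube $Q$ has a $\sigma$-field $\mathcal F_Q$ and an $\mathcal F_Q$-measurable variable $m_Q\ge0$ such that, for every child $Q'$ of $Q$, we have $\mathcal F_Q\subset\mathcal F_{Q'}$ and*
$$E[e^{-m_{Q'}}\mid\mathcal F_Q]\le e^{-2m_Q},\qquad P(L\text{ has a zero in }Q\mid\mathcal F_Q)\le e^{-m_Q}.\tag{13}$$
*Then a.s. on the event $\{\min_{Q\in\mathcal Q_k}m_Q\to\infty\}$, $L$ has no zero in $Q_0$.*

*Proof.* Choose $t$ with $e^t>b^d$. Let $E_j$ be the event that $m_Q\ge t$ for all cubes of generation at least $j$. For $Q_n\in\mathcal Q_n$ with ancestors $Q_k$, successive conditioning gives
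$$P(E_j,\ L\text{ has a zero in }Q_n)\le E\big[e^{-m_{Q_n}};\ m_{Q_k}\ge t\text{ for }j\le k<n\big]\le e^{-t(n-j)}.$$
Sum over the $b^{dn}$ cubes, let $n\to\infty$, and take the union over $j$. ∎

It remains to find such variables whose minimum tends to infinity on $\{U\subset\mathcal R\}$. The construction depends on whether $V$ is locally integrable. For $\beta=1$, the first case below is $d=2$ and the second is $d=3$.

### 7.1 The case $a\ge d$

For $Q\in\mathcal Q_k$ put
$$r_Q=d\varepsilon_k,\quad K_Q=\bar B(x_Q,r_Q),\quad \mathcal F_Q=\mathcal F_{K_Q},\quad Y_Q=|Z^{x_Q,r_Q}|,\quad m_Q=\delta Y_Q .$$
Then $Q\subset B(x_Q,r_Q/2)$, and $K_{Q'}\subset K_Q\subset U$ for each child $Q'$.

By Lemma 5 and scaling, the second inequality in (13) holds for small $\delta$. Fix such a $\delta\le c_02^{-a-1}$. With $x'=(x_{Q'}-x_Q)/r_Q$,
$$E_\mu[e^{-m_{Q'}}\mid\mathcal F_Q]=\exp\Big(-\int b^au_\delta\big(b(y-x')\big)\,Z^{x_Q,r_Q}(dy)\Big).$$
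Here $1/2\le|y-x'|\le3/2$. By Lemma 6, the integrand converges uniformly to $V(y-x')$ as $b\to\infty$. It therefore exceeds $2\delta$ for large $b$, and (13) holds.

Let $U_Q=U\setminus\operatorname{supp}\mathcal O^{K_Q}$ be the part of $U$ left uncovered by the frozen process. This open set is $\mathcal F_Q$-measurable, and it contains both $\operatorname{int}K_Q$ and $U\setminus\mathcal R$. It contains a point at distance at least $c|U_Q|^{1/d}$ from $\partial K_Q$: take $x_Q$ if $|U_Q|\le Cr_Q^d$, and compare volumes otherwise.

If $U\subset\mathcal R$, the continuation must hit this point. By (F1) and $a\ge d$,
$$P_\mu(U\subset\mathcal R\mid\mathcal F_Q)\le CY_Q\Big(\frac{r_Q^d}{|U_Q|}\Big)^{a/d}\le CY_Q\frac{r_Q^d}{|U_Q|}.$$
On the other hand, the event $E_Q=\{r_Q/2<\operatorname{dist}(x_Q,\mathcal R)\le r_Q\}$ satisfies
$$P_\mu(E_Q\mid\mathcal F_Q)\ge e^{-CY_Q}\mathbf 1\{Y_Q>0\}.$$
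Combining these bounds, for every $t<\infty$,
$$P_\mu(U\subset\mathcal R,\ Y_Q\le t)\le C_t\,E_\mu\Big[\frac{r_Q^d}{|U_Q|};\,E_Q\Big]\le C_t\,E_\mu\Big[\frac{r_Q^d}{|U\setminus\mathcal R|};\,E_Q\Big].\tag{14}$$

On $E_Q$, the open ball inscribed in $Q$ consists of points of $U$ whose distance to $\mathcal R$ lies in $(r_Q/4,2r_Q)$. Since $b\ge8$, these balls are pairwise disjoint, even across generations. So
$$\sum_Qr_Q^d\,\mathbf 1_{E_Q}\le C\,|U\setminus\mathcal R| ,$$
where the sum is over cubes of all generations. Thus the probabilities in (14) are summable. By Borel–Cantelli, a.s. on $\{U\subset\mathcal R\}$ only finitely many cubes have $Y_Q\le t$. As $t$ is arbitrary, Lemma 10 gives (12).

### 7.2 The case $a<d$

Here we reveal the whole process from large scales to small ones. We use the skeleton decomposition of [EO, BKM], with a growing family of skeletons as in [DW]. We prove the form that we need. Put $\theta_k=\varepsilon_k^{-a}$.

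**Lemma 11.** *On some probability space there are a random measure $\mathcal O$, distributed as under $P_\mu$, and random finite measures $\mu_0,\mu_1,\dots$ with the following properties. Write $\mathcal G_k=\sigma(\mu_0,\dots,\mu_k)$.*

- *(a) Given $\mathcal G_k$, $\mathcal O$ is distributed as under $P^{\theta_k}_{\mu_k}$.*
- *(b) The set $\Omega\cap\operatorname{supp}\mu_k$ is Lebesgue null.*
- *(c) Up to null sets, $\mathcal O$ is $\mathcal G_\infty$-measurable.*

*Proof.* Let $0\le\theta<\theta'$ and $h=\theta'-\theta$. Define
$$\pi_0=\frac{\psi(\theta')-\psi(\theta)}h,\qquad\pi_1=0,\qquad\pi_n(s)=\frac{(-1)^nh^{n-1}}{n!}\psi^{(n)}(\theta'+s)\quad(n\ge2).$$
Each $\pi_n$ is completely monotone on $[0,\infty)$, and $\psi'(\theta'+s)-\psi'(\theta')$ is a Bernstein function of $s$. Taylor expansion about $\theta'$ gives
$$\sum_n\pi_n(0)=\psi'(\theta'),\qquad\sum_nn\,\pi_n(0)=\psi'(\theta')-\psi'(\theta).$$

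Consider a branching Brownian motion in which particles die at rate $\psi'(\theta')$ and leave $n$ children with probability $\pi_n(0)/\psi'(\theta')$. The mean number of children is at most $1$ and $\pi_0>0$, so its tree is finite. Each particle deposits mass along its path according to a subordinator with Laplace exponent $\psi'(\theta'+s)-\psi'(\theta')$. At a branching into $n\ge2$ children, an atom is also deposited, whose mass has Laplace transform $\pi_n(s)/\pi_n(0)$. Let $\chi$ be the total deposited measure.

Fix a smooth bounded $f\ge0$. Put $v(y)=\mathbb N_y^\theta(1-e^{-\mathcal O(f)})$, and define $v'$ likewise with $\theta'$. Let
$$g=\frac{(\theta'+v')-(\theta+v)}h=\frac1h\,\mathbb N_\cdot\Big[\big(e^{-\psi(\theta)\sigma}-e^{-\psi(\theta')\sigma}\big)e^{-\mathcal O(f)}\Big]\in[0,1].$$
Subtract the equations $\Delta v=\psi_\theta(v)-f$ and $\Delta v'=\psi_{\theta'}(v')-f$, and expand $\psi$ about $\theta'+v'$. This gives
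$$\big(\psi'(\theta'+v')-\Delta\big)g=\sum_n\pi_n(v')\,g^n .$$
By the Feynman–Kac formula, with $W$ a Brownian motion with generator $\Delta$,
$$g(y)=E_y\int_0^\infty e^{-\int_0^t\psi'(\theta'+v'(W_s))ds}\sum_n\pi_n(v'(W_t))\,g(W_t)^n\,dt .$$
Conditioning on the first death shows that $y\mapsto E_ye^{-\chi(v')}$ satisfies the same equation. Since the tree is finite, iteration shows that the equation has only one solution with values in $[0,1]$. So $g(y)=E_ye^{-\chi(v')}$.

Given a finite measure $m$, let $m'$ be $m$ plus the deposits of independent trees started from a Poisson process of intensity $hm$. Then
$$Ee^{-m'(v')}=e^{-m(v')-h\,m(1-g)}=e^{-m(v)}.$$
So the law of $\mathcal O$ under $P^\theta_m$ is the average of its laws under $P^{\theta'}_{m'}$.

Apply this step along $0<\theta_0<\theta_1<\cdots$, starting from $\mu$, to get a Markov chain $(\mu_k)$. The laws of $(\mathcal O,\mu_0,\dots,\mu_k)$ prescribed by (a) are consistent in $k$, so Kolmogorov's extension theorem applies. Each step adds finitely many Brownian paths to the support. Since $d\ge2$, this gives (b).

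For (c), put $\Theta_k(f)=E[e^{-\mathcal O(f)}\mid\mathcal G_k]$ and $\lambda_k=\theta_k^q$. By (a) and (F1),
$$0\le\log\frac{\Theta_k(2f)}{\Theta_k(f)^2}=\mathbb N^{\theta_k}_{\mu_k}\big[(1-e^{-\mathcal O(f)})^2\big]\le\|f\|_\infty^2\,\mathbb N^{\theta_k}_{\mu_k}(\sigma^2)\le C|\mu_k|\lambda_k^{1/q-2}.$$
Also $-\log\Theta_k(1)=|\mu_k|\big((\lambda_k+1)^{1/q}-\lambda_k^{1/q}\big)$. This has a finite limit, since $E[e^{-\sigma}\mid\mathcal G_\infty]>0$. So $|\mu_k|\lambda_k^{1/q-1}$ is bounded, and the displayed bound tends to $0$. Hence $e^{-\mathcal O(f)}$ has zero conditional variance given $\mathcal G_\infty$, for every such $f$. ∎

Let $Q_*=[-\frac12,\frac12]^d$ and
$$\Gamma(y)=\mathbb N_y^1(\mathcal O(Q_*))=(q-\Delta)^{-1}\mathbf 1_{Q_*}(y).$$
This function is positive and continuous, vanishes at infinity, and satisfies $\Delta\Gamma=q\Gamma$ off $Q_*$.

**Lemma 12.** *There are $c_*,C>0$ such that, for all $y\in\mathbb R^d$,*
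$$\mathbb N^1_y\big(\inf\nolimits_{Q_*}L\ge c_*\big)\ge c_*\Gamma(y),\qquad\int_{Q_*}\mathbb N^1_y(x\in\mathcal R)\,dx\le C\,\Gamma(y).$$

*Proof.* Let $K=\bar B_d$. By Lemma 5, there are $c,c'>0$ such that $\zeta(y)=\mathbb N_y^1(\inf_{Q_*}L\ge c)$ is at least $c'$ on $K$. Off $K$, (F3) gives
$$\zeta(y)\ge u(y):=\mathbb N^1_y(1-e^{-c'|Z_K|}).$$
The function $u$ solves $\Delta u=\psi_1(u)$ with boundary value $c'$. We have $\psi_1(v)\le qv+v^2$. For small $t>0$, the function $W=t\Gamma+4t^2\Gamma^2$ satisfies $W\le2t\Gamma\le c'$. Off $K$ it also satisfies
$$\Delta W\ge qW+4qt^2\Gamma^2\ge qW+W^2\ge\psi_1(W).$$
Comparison gives $u\ge W\ge t\Gamma$ off $K$. This proves the first bound.

The function $w(y)=\mathbb N_y^1(0\in\mathcal R)$ is at most $V(y)$ and satisfies $\Delta w=\psi_1(w)\ge qw$ off the origin. Since $a<d$, the function $\bar w=w*\mathbf 1_{Q_*}$ is bounded. It vanishes at infinity and satisfies $\Delta\bar w\ge q\bar w$ off $Q_*$. So $\bar w\le C\Gamma$ on $K$, and hence everywhere by the maximum principle. ∎

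We now prove (12) on the space of Lemma 11. For $Q\in\mathcal Q_k$, put $\mathcal F_Q=\mathcal G_k$ and, with $\delta=c_*/4$,
$$J_Q=\delta\,\varepsilon_k^{-a-2}\mathcal O(Q),\qquad m_Q=-\log E[e^{-J_Q}\mid\mathcal G_k],\qquad\Gamma_Q=\varepsilon_k^{-a}\int\Gamma\Big(\frac{y-x_Q}{\varepsilon_k}\Big)\mu_k(dy).$$
Since $aq=a+2$, rescaling by $\varepsilon_k$ sends $\mathbb N^{\theta_k}$ to $\varepsilon_k^{-a}\mathbb N^1$. Thus $m_Q\le E[J_Q\mid\mathcal G_k]=\delta\Gamma_Q$.

Given $\mathcal G_k$, $\mathcal O$ is distributed as a Poisson sum of clusters with intensity $\mathbb N^{\theta_k}_{\mu_k}$. By Lemma 12, the clusters with $\inf_QL\ge c_*\varepsilon_k^\nu$ have intensity at least $c_*\Gamma_Q$. One such cluster excludes zeros in $Q$. This gives the second inequality in (13).

Each such cluster contributes at least $\delta c_*$ to $J_Q$, so $m_Q\ge c\,\Gamma_Q$. It contributes at least $\delta c_*b^\nu$ to $J_{Q'}$, for each child $Q'$. Choose $b$ with $\delta c_*b^\nu\ge\log2$. Then
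$$E[e^{-m_{Q'}}\mid\mathcal G_k]=E[e^{-J_{Q'}}\mid\mathcal G_k]\le e^{-c_*\Gamma_Q/2}\le e^{-2m_Q},$$
which is the first inequality in (13).

By Lemma 11(b), almost every $x\in Q$ lies outside $\operatorname{supp}\mu_k$. For such $x$,
$$P(x\notin\mathcal R\mid\mathcal G_k)=\exp\big(-\mathbb N^{\theta_k}_{\mu_k}(x\in\mathcal R)\big).$$
Average over $x\in Q$, and use Jensen's inequality and Lemma 12. For every $Q\in\mathcal Q_k$ this gives
$$P(U\not\subset\mathcal R\mid\mathcal G_k)\ge e^{-C\Gamma_Q}\ge e^{-C'm_Q}.$$
By Lemma 11(c) and Lévy's zero–one law, the left side tends to $0$ a.s. on $\{U\subset\mathcal R\}$. So $\min_{Q\in\mathcal Q_k}m_Q\to\infty$ on that event, and Lemma 10 gives (12). This completes the proof of part 1 of Theorem 1. ∎

## 8. The starting point

Under $P_{\delta_0}$, and by transfer under $\mathbb N_0$, we have proved the almost sure statements of Theorem 1 and Corollary 3 on $\mathbb R^d\setminus\{0\}$. It remains to show that $L(0)>0$. Then $L$ is bounded away from zero near $0$, and $\partial\mathcal R$ is a nonempty compact subset of $\mathbb R^d\setminus\{0\}$. Since $\mathcal R=\overline{\{L>0\}}$ by Lemma 4, all remaining assertions follow.

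By (F1), it suffices to treat $\mathbb N_0$. Under $\mathbb N_y$, the set $\mathcal R\cap\{L=0\}$ is contained in $\partial\mathcal R\cup\{y\}$, so it is Lebesgue null. By Fubini's theorem and (F2), $\mathbb N_y(0\in\mathcal R,\,L(0)=0)=0$ for $y\ne0$. Thus, for $0<|y|<1$,
$$f(y):=\mathbb N_y\big(L(0)=0,\ \mathcal R\not\subset B_1\big)=\mathbb N_y\big(\mathcal R\text{ meets }\{0\}\cup B_1^c\big)-V(y).$$

The function $f$ is bounded on $\bar B_{1/2}\setminus\{0\}$ by (F1). By (F4) and convexity, $\Delta f\ge qA|y|^{-2}f$. Both $|y|^{p+2-d}$ and $|y|^{-p}$ solve the corresponding linear equation. Comparing $f$ with $C|y|^{p+2-d}+\eta|y|^{-p}$ and letting $\eta\to0$ gives $f(y)\le C|y|^{p+2-d}$ near $0$.

Apply (F3) with $K=B_r^c$. Since $p+2-d>0$,
$$\mathbb N_0\big(L(0)=0,\ \mathcal R\not\subset B_1\big)\le\mathbb N_0\big(Z_K(f)\big)\le Cr^{p+2-d}\longrightarrow0\qquad(r\to0).$$
By scaling, $\mathbb N_0(L(0)=0)=0$. This completes the proofs of Theorem 1 and Corollary 3. ∎
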